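# A linear bound for Burr's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burr conjectured in 1980 that every digraph of chromatic number $2k-2$ contains every oriented tree on $k$ vertices. The best known general bound was $O(k\log k)$. We prove that chromatic number $(16+o(1))k$ suffices. We also prove the conjecture asymptotically for all trees of diameter $o(k/\log k)$, and hence for almost all trees. For oriented paths, chromatic number $10k$ suffices for every $k$.

## 1. Introduction

The chromatic number $\chi(D)$ of a digraph is that of its underlying graph. For an oriented tree $T$, let $u(T)$ be the least integer $c$ such that every digraph with chromatic number at least $c$ contains $T$ as a subdigraph. Let $f(k)$ be the maximum of $u(T)$ over oriented trees with $k$ vertices.

**Conjecture (Burr [4]).** $f(k)=2k-2$ for all $k\ge2$.

The lower bound holds because a regular tournament on $2k-3$ vertices contains no out-star on $k$ vertices. The known upper bounds are as follows.

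| Upper bound on $f(k)$ | Source |
|---|---|
| $(k-1)^2$ | Burr [4] |
| $k^2/2-k/2+1$ | Addario-Berry, Havet, Linhares Sales, Reed and Thomassé [1] |
| $O(k^{3/2})$ | Bessy, Gonçalves and Reinald [3] |
| $31\log_2(k!)=O(k\log k)$ | Fan, Lu and Chen [5] |

Kühn, Mycroft and Osthus [7] proved the conjecture for tournament hosts and large $k$. For antidirected trees it was recently settled by Santos, Stein and Williams and by Riordan and Scott (see [5]). To our knowledge, no linear bound was known even for all oriented paths or for all arborescences. For paths with $m$ blocks, [3] gives the bound $(m+3)k/2$.

Every acyclic $k$-chromatic digraph contains every oriented tree on $k$ vertices [1]. This motivated the search for acyclic subgraphs of large chromatic number by Nassar and Yuster [8], Fox, Kwan and Sudakov [6], and Yuster [10]. A construction in [6] shows that this route cannot give a bound better than $k^{4/3-o(1)}$.

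We determine the order of magnitude of $f(k)$.

**Theorem 1.** $f(k)\le 16k+O(k^{3/4}\log k)$. In particular, $f(k)=\Theta(k)$.

Unless the tree contains a path of nearly linear length, we obtain the conjectured constant.

**Theorem 2.** If $T$ is an oriented tree with $k$ vertices whose underlying tree has diameter $o(k/\log k)$, then $u(T)\le(2+o(1))k$.

Out-stars show that the constant $2$ is best possible. A random labelled tree has diameter of order $\sqrt k$ [9], so Theorem 2 applies to all orientations of almost all trees.

For paths the proof is elementary and has no error term.

**Theorem 3.** Every oriented path $P$ with $k$ vertices satisfies $u(P)\le10k$.

The exact conjecture remains open.

**Method and credit.** Fan, Lu and Chen add one leaf at a time. For each leaf they set aside a dominating set of chromatic number $O(\log k)$, and they show that such a set may need logarithmically many colours. A linear bound must therefore spread this cost over many vertices. We use three new ingredients.

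1. A partition lemma (Lemma 6). After setting aside $2b$ colours, deleting any $s$ other vertices prevents at most $2s$ of the other vertices from starting a directed path on $b$ vertices.
2. An embedding scheme (Proposition 12) in which all changes of direction along the tree together cost $O(k)$ colours.
3. An absorbing lemma for long directed paths (Lemma 9), used at branch vertices.

The division into trees with many leaves and trees with few leaves follows [3]. The layering in Lemma 7, the use of Brouwer's theorem with the local lemma, and the separate treatment of vertices of small out-degree come from [5]. Lemmas 5, 10 and 13 extend arguments of that paper.

## 2. Preliminaries

Digraphs are finite, with no loops or parallel arcs. We write $\chi(X)$ for $\chi(D[X])$, and $N^+(v)$ for the out-neighbourhood of $v$. Logarithms are natural. A **$b$-path** is a directed path with $b$ vertices, and its first vertex **starts** it. We always list strong components as $K_1,K_2,\dots$ so that every arc between two components goes from the later one to the earlier one.

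We use the following standard facts.

* **(F1)** $\chi(X\cup Y)\le\chi(X)+\chi(Y)$.
* **(F2)** If each arc can be assigned to one of its ends so that every vertex receives at most $s$ arcs, then $\chi(D)\le2s+1$. Indeed, every subgraph has average degree at most $2s$. This applies when all out-degrees are at most $s$.
* **(F3)** (Gallai–Hasse–Roy–Vitaver.) A digraph with no $b$-path has chromatic number at most $b-1$.

We also need a known rooted form of (F3).

**Lemma 4.** If $D$ is strongly connected and $\chi(D)\ge b$, then every vertex $z$ starts a $b$-path.

*Proof.* Choose a spanning out-tree rooted at $z$ that maximises the sum of the depths. Suppose an arc $x\to y$ joins vertices of equal depth. Then $y\ne z$, and $x$ is not a descendant of $y$. Making $x$ the parent of $y$ increases the sum, a contradiction. So depth is a proper colouring, and some vertex has depth at least $b-1$. ∎

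A set $A$ **$b$-absorbs** a vertex $v\notin A$ if some out-neighbour of $v$ starts a $b$-path in $D[A]$. The set $A$ is **$b$-absorbing** in $D$ if it $b$-absorbs every vertex outside $A$.

**Lemma 5.** Let $K_1,\dots,K_m$ be the strong components of $D$. Let $A_i\subseteq K_i$, and suppose that for each $i$ no vertex of $A_i$ is $b$-absorbed by $A_1\cup\dots\cup A_{i-1}$. Then
$$\chi(A_1\cup\dots\cup A_m)\le b-1+\max_i\chi(A_i).$$

*Proof.* Let $A=\bigcup_i A_i$, and let $A'$ be the set of vertices that start a $b$-path in $D[A]$. By (F3), $\chi(A\setminus A')\le b-1$.

A directed path in $D[A]$ starting in $A_j$ stays in $A_1\cup\dots\cup A_j$. So by hypothesis there is no arc from $A_i$ to $A'\cap A_j$ with $j<i$. Hence there are no arcs between distinct sets $A'\cap A_i$, and $\chi(A')\le\max_i\chi(A_i)$. ∎

## 3. The partition lemma

**Lemma 6.** For every digraph $D$ and every integer $b\ge1$, there is a partition $V(D)=A\cup B\cup R$ with the following properties.

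1. $\chi(A)\le2b-2$.
2. Every $y\in B$ has an out-neighbour $y'$ that starts a $b$-path in $D[A]$ and from which $y$ cannot be reached in $D-R$.
3. For every $U\subseteq V(D)$, at most $|U|$ vertices of $R$ fail to start a $b$-path in $D-U$. The vertices of $R\cap U$ are counted as failing.

*Proof.* Call a set $S$ *feasible* if every strong component of $D-S$ has chromatic number less than $b$. The set $V(D)$ is feasible. Let $R$ be a feasible set of minimum size.

Let $K_1,K_2,\dots$ be the strong components of $D-R$. In this order, let $A_i$ be the set of vertices of $K_i$ that are not $b$-absorbed by $A_1\cup\dots\cup A_{i-1}$. Put $A=\bigcup_i A_i$ and $B=V(D)\setminus(A\cup R)$.

Lemma 5 gives (1). A vertex of $B\cap K_i$ is $b$-absorbed by $A_1\cup\dots\cup A_{i-1}$, and no vertex of this set reaches $K_i$ in $D-R$. This gives (2).

For (3), let $Z\subseteq R$ be the set of failing vertices. We claim that $R'=(R\setminus Z)\cup U$ is feasible. Let $K$ be a strong component of $D-R'$.

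* If $K\cap Z=\emptyset$, then $D[K]$ is a strongly connected subdigraph of $D-R$, so $\chi(K)<b$.
* If $K$ contains some $z\in Z$, then $z$ starts no $b$-path in $D[K]$, because $K\cap U=\emptyset$. So $\chi(K)<b$ by Lemma 4.

By minimality, $|R|\le|R'|\le|R|-|Z|+|U|$. Thus $|Z|\le|U|$. ∎

## 4. Digraphs of bounded out-degree

This section is not needed for Theorem 3.

### 4.1 Layering and sampling

**Lemma 7.** Let $d,q\ge2$ be integers, and let all out-degrees of $D$ be less than $d$. There is a partition $V(D)=V_1\cup\dots\cup V_q$ such that, for each $j$, every strong component of $D-V_j$ induces a digraph with all in-degrees less than $d^q$.

*Proof.* Let $w(v)=\sum_{s\ge0}d^{-s}a_s(v)$, where $a_s(v)$ counts the directed walks with $s$ arcs ending at $v$. The series converges because $a_s(v)\le|V(D)|(d-1)^s$. We have
$$\sum_{x:\,x\to v}w(x)=d\,(w(v)-1)<d\,w(v).\tag{1}$$
Put $\lambda(v)=\lfloor\log_d w(v)\rfloor$. By (1), $\lambda$ decreases by at most one along any arc.

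Let $V_j=\{v:\lambda(v)\equiv j\pmod q\}$. Along a directed path in $D-V_j$, the value of $\lambda$ cannot descend past an integer congruent to $j$. So on a strong component $K$ of $D-V_j$, its values lie among $q-1$ consecutive integers. Hence $w(x)>w(v)/d^{q-1}$ for all $x,v\in K$. By (1), each $v\in K$ has fewer than $d^q$ in-neighbours in $K$. ∎

**Lemma 8.** Let $0<\delta\le1$ and $M\ge2$. Let $\mathcal F$ be a family of subsets of a finite set $V$, each of size at most $M$, with each point in at most $M$ members. Let $x\in[0,1]^V$, and write $x(F)=\sum_{v\in F}x_v$. Then there is $P\subseteq V$, containing every $v$ with $x_v=1$ and no $v$ with $x_v=0$, such that
$$\bigl||P\cap F|-x(F)\bigr|\le\delta\,x(F)+15\delta^{-1}\log M\qquad\text{for all }F\in\mathcal F.$$

*Proof.* Put each $v$ in $P$ independently with probability $x_v$. Fix $F$, and let $a$ be the right-hand side above, so that $x(F)\le a/\delta$. By Chernoff's inequality, the condition for $F$ fails with probability at most
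$$2\exp\left(-\frac{a^2}{2x(F)+2a/3}\right)\le2e^{-\delta a/3}\le2M^{-5}.$$
Each of these bad events is mutually independent of all but at most $M^2-1$ of the others. Since $e\cdot2M^{-5}\cdot M^2<1$, the symmetric Lovász local lemma [2] shows that with positive probability none occurs. ∎

### 4.2 Absorbing a long directed path

Fix $d_0$ such that $d^{1/4}\ge480\log(2d^2)$ for all $d\ge d_0$.

**Lemma 9.** Let $d\ge d_0$ and $b\ge1$ be integers. Every digraph $D$ with all out-degrees less than $d$ has a $b$-absorbing set of chromatic number at most $6b+20d^{3/4}$.

*Proof.* In Steps 1–3 we assume also that all in-degrees are less than $d^2$, and find a $b$-absorbing set of chromatic number at most $2b+1+10d^{3/4}$.

Lemma 8 with $\delta=1/4$, $M=2d^2$ and $x_v=d^{-1/4}$ gives the following statement.

> $(*)$ Consider a family of sets of size less than $d$, with each point in at most $2d^2$ members. There is a subset of the ground set that contains at most $2d^{3/4}$ points of every member, and at least $\frac12d^{-1/4}|F|$ points of every member $F$ with $|F|\ge\frac12d^{1/2}$.

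Take the partition $A,B,R$ from Lemma 6. The set $A$ already $b$-absorbs every vertex of $B$, so we must deal with $R$.

*Step 1: a sample of $R$.* Let $R_0$ be the set of vertices of $R$ with fewer than $d^{3/4}$ out-neighbours in $R$. Apply $(*)$ to the sets $N^+(v)\cap R$ for $v\in R$. We obtain $P\subseteq R$ such that $D[P]$ has out-degrees at most $2d^{3/4}$, and every vertex of $R\setminus R_0$ has at least $\frac12d^{1/2}$ out-neighbours in $P$.

*Step 2: distinct exits.* Let $P'$ be the set of vertices of $P$ that start no $b$-path in $D[A\cup P]$. An *exit* of $r\in P'$ is a vertex $y\in B$ such that some directed path from $r$ to $y$ has all its internal vertices in $A$.

Fix $Z\subseteq P'$, and let $E$ be the set of all exits of vertices of $Z$. Put $U=E\cup(R\setminus Z)$. Every directed path in $D-U$ that starts in $Z$ stays in $A\cup Z$. Otherwise its first vertex outside $A\cup Z$ would lie in $B$ and be an exit of the last vertex of $Z$ before it, and so would belong to $U$.

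It follows that no vertex of $Z$ starts a $b$-path in $D-U$. Neither does any vertex of $R\setminus Z$, since these have been deleted. Lemma 6(3) gives
$$|R|\le|U|=|E|+|R|-|Z|.$$
So $|E|\ge|Z|$ for every $Z\subseteq P'$. By Hall's theorem there is an injection $\phi:P'\to B$ such that $\phi(r)$ is an exit of $r$ for every $r$.

*Step 3: a sample of the exits.* Let $R_1$ be the set of $v\in R\setminus R_0$ with $N^+(v)\cap P\subseteq P'$. Apply $(*)$ to the sets
$$N^+(y)\cap B\quad(y\in B)\qquad\text{and}\qquad\phi(N^+(v)\cap P)\quad(v\in R_1).$$
Each point lies in at most $2d^2$ of these sets because $\phi$ is injective. The sets of the second kind have size at least $\frac12d^{1/2}$. We obtain $Q\subseteq B$ such that $D[Q]$ has out-degrees at most $2d^{3/4}$, and $Q$ meets $\phi(N^+(v)\cap P)$ for every $v\in R_1$.

Put $A^*=A\cup R_0\cup P\cup Q$. By (F1) and (F2),
$$\chi(A^*)\le(2b-2)+(2d^{3/4}+1)+2(4d^{3/4}+1)=2b+1+10d^{3/4}.$$

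We check that $A^*$ $b$-absorbs every $v\notin A^*$. This is clear if $v\in B$, or if $v$ has an out-neighbour in $P\setminus P'$. Otherwise $v\in R_1$, so $v$ has an out-neighbour $r\in P'$ with $y=\phi(r)\in Q$.

Take a directed path from $r$ to $y$ with internal vertices in $A$. Take also the $b$-path in $D[A]$ starting at the out-neighbour $y'$ given by Lemma 6(2). These paths are disjoint: a common vertex would be internal to the first path, and then $y'$ would reach $y$ in $D-R$. Joining them by the arc $y\to y'$ shows that $r$ starts a $b$-path in $D[A^*]$.

*Step 4: arbitrary in-degrees.* Apply Lemma 7 with $q=2$. For $j\in\{1,2\}$, the strong components $K_1,K_2,\dots$ of $D[V_j]$ have in-degrees less than $d^2$.

In order, let $W_i$ be the set of vertices of $K_i$ not $b$-absorbed by $A_1\cup\dots\cup A_{i-1}$, and let $A_i$ be the $b$-absorbing set of $D[W_i]$ given by Steps 1–3. Then $\bigcup_i A_i$ is $b$-absorbing in $D[V_j]$. By Lemma 5 it has chromatic number at most $3b+10d^{3/4}$. The union of the sets obtained for $j=1$ and $j=2$ is as required. ∎

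### 4.3 Multiple domination

**Lemma 10.** For every $\varepsilon>0$ there is $C\ge2$ with the following property. Let $d\ge2$ and $\ell\ge C\log d$ be integers, and let all out-degrees of $D$ be less than $d$. Then there is a set $A$ with $\chi(A)\le(2+\varepsilon)\ell$ such that every vertex outside $A$ has at least $\ell$ out-neighbours in $A$.

*Proof.* Choose an integer $q\ge2+21/\varepsilon$. Put $\delta=1/q\le1/3$, $C=15q^4$ and $h=\lceil\ell/(q-1)\rceil$. Then
$$\delta h\ge15q^2\log d\ge1\qquad\text{and}\qquad h\le\ell/(q-2).$$
Let $V_1,\dots,V_q$ be given by Lemma 7.

**Claim.** Every induced subdigraph $G$ of any $D-V_j$ has a vertex set $S$ with $\chi(S)\le(2+17\delta)h$ such that every vertex of $G-S$ has at least $h$ out-neighbours in $S$.

To prove this, process the strong components of $G$ in order. Let $K$ be the current component and $S'$ the set chosen in earlier components. For $x\in[0,1]^K$ and $v\in K$, put
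$$\mu_v(x)=|N^+(v)\cap S'|+x(N^+(v)\cap K).$$
By Brouwer's fixed point theorem, there is $x\in[0,1]^K$ with
$$x_v=\min\bigl\{1,\max\{0,(1+3\delta)h+1-\mu_v(x)\}\bigr\}\qquad\text{for all }v\in K.$$
Apply Lemma 8 to this $x$ and the sets $N^+(v)\cap K$ for $v\in K$, with $M=d^q$. Add the resulting set $P$ to $S'$.

The number of out-neighbours of $v\in K$ in $S'\cup P$ differs from $\mu_v(x)$ by at most $\delta\mu_v(x)+\delta h$. Later components do not change this number. There are two cases.

* If $v\notin P$, then $x_v<1$, so $\mu_v(x)>(1+3\delta)h$. The number is at least $(1-\delta)(1+3\delta)h-\delta h\ge h$.
* If $v\in P$, then $x_v>0$, so $\mu_v(x)<(1+4\delta)h$. The number is at most $(1+\delta)(1+4\delta)h+\delta h\le(1+8\delta)h$.

The claim follows from (F2).

For $j=1,\dots,q$ in turn, apply the claim to $G_j=D-(V_j\cup S_1\cup\dots\cup S_{j-1})$ to obtain $S_j$. Let $A$ be the union of these disjoint sets. A vertex outside $A$ lies in $q-1$ of the digraphs $G_j$, so it has at least $(q-1)h\ge\ell$ out-neighbours in $A$. Finally,
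$$\chi(A)\le(2q+17)h\le\frac{2q+17}{q-2}\,\ell\le(2+\varepsilon)\ell.\qquad∎$$

## 5. Trees with few leaves

Fix a digraph $D$, integers $n,b\ge1$, and sets $A\subseteq W\subseteq V(D)$. Call a vertex $v\notin A$ **extendable** if the following holds: for every $U\subseteq V(D)\setminus A$ with $v\in U$ and $|U|<n$, there is a directed path $v\to v_1\to\dots\to v_b$ with $v_1,\dots,v_b\in W\setminus U$.

**Lemma 11.** Let $D,n,b$ and $W$ be given.

**(a)** There is $A\subseteq W$ with $\chi(A)\le2b$ such that every vertex outside $A$ with at least $2n$ out-neighbours in $W\setminus A$ is extendable.

**(b)** Let $d\ge\max\{2n,d_0\}$ be an integer. There is $A\subseteq W$ with $\chi(A)\le8b+20d^{3/4}$ such that the conclusion of (a) holds and, in addition, every vertex of $W\setminus A$ is extendable.

*Proof.* (a) Apply Lemma 6 to $D[W]$, obtaining $A,B,R$. Let $U$ be as in the definition. Since $U\cap A=\emptyset$, every vertex of $B\setminus U$ starts a $b$-path in $D[W\setminus U]$. So do all but at most $|U|$ vertices of $R$. Thus at most $2|U|<2n$ vertices of $W\setminus A$ fail to start such a path, and some out-neighbour of $v$ starts one.

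(b) Let $A'$ be the set from (a). Let $W'$ be the set of vertices of $W\setminus A'$ with fewer than $2n$ out-neighbours in $W\setminus A'$. Lemma 9 gives a $b$-absorbing set $A''$ of $D[W']$. Put $A=A'\cup A''$.

A vertex outside $A$ with at least $2n$ out-neighbours in $W\setminus A'$ is extendable by (a). Every other vertex of $W\setminus A$ lies in $W'\setminus A''$. It is extendable by a path in $A''$, which avoids $U$. ∎

By reversing all arcs, Lemma 11 also holds for in-neighbours and paths directed towards $v$. Below, a $+$-neighbour is an out-neighbour and a $-$-neighbour is an in-neighbour.

**Proposition 12.** Let $T$ be an oriented tree with $n\ge2$ vertices and $L$ leaves. For every integer $d\ge\max\{2n,d_0\}$,
$$u(T)\le16n+40Ld^{3/4}.$$
If $T$ is a path, then $u(T)\le10n$.

*Proof.* **Decomposing the tree.** Root $T$ at a leaf. A *turn* is a source or sink of degree two. A *branch vertex* is a vertex of degree at least three. Cutting $T$ at all turns and branch vertices partitions its arcs into directed paths, which we call *segments*.

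The *top* of a segment is its end nearer the root. Its *sign* is $+$ if it is directed away from the root, and $-$ otherwise. The two segments at a turn have opposite signs. A segment is *branching* if its top is a branch vertex. The number of branching segments is
$$\sum_{\deg v\ge3}(\deg v-1)\le2\sum_{\deg v\ge3}(\deg v-2)=2(L-2).$$

Number the segments $S_1,\dots,S_m$ so that each precedes all segments between it and the root. Then $S_m$ contains the root. Let $S_i$ have sign $\sigma_i$ and $b_i$ arcs, so that $\sum_i b_i=n-1$.

**Preparing the host.** Let $D$ be any digraph. We define two decreasing sequences of sets $Y_i^+$ and $Y_i^-$, starting with $Y_0^+=Y_0^-=V(D)$.

At step $i=1,\dots,m$, apply Lemma 11 in direction $\sigma_i$, with $W=Y_{i-1}^{-\sigma_i}$ and $b=b_i$. Use part (b) if $S_i$ is branching, and part (a) otherwise. Let $A_i$ be the resulting set, and put
$$Y_i^{-\sigma_i}=Y_{i-1}^{-\sigma_i}\setminus A_i,$$
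$$Y_i^{\sigma_i}=\bigl\{v\in Y_{i-1}^{\sigma_i}\setminus A_i:\ v\text{ has at least }2n\ \sigma_i\text{-neighbours in }Y_i^{-\sigma_i}\bigr\}.$$
With respect to step $i$, every vertex of $Y_i^{\sigma_i}$ is extendable. If $S_i$ is branching, then every vertex of $Y_i^+\cup Y_i^-$ is extendable.

**If $Y_m^{\sigma_m}\ne\emptyset$, then $D$ contains $T$.** Map the root into $Y_m^{\sigma_m}$. We embed $S_m,S_{m-1},\dots,S_1$ in this order, mapping all vertices of $S_j$ other than its top into $Y_{j-1}^{-\sigma_j}$.

Suppose we have reached $S_i$. Let $U$ be the set of vertices used so far, and let $v\in U$ be the image of the top of $S_i$. Then $|U|<n$. Since both sequences decrease, $U\subseteq Y_i^+\cup Y_i^-$, and so $U\cap A_i=\emptyset$. The vertex $v$ is extendable with respect to step $i$ in each of the three possible cases.

* If the top is the root, then $i=m$ and $v\in Y_m^{\sigma_m}$.
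* If the top is a turn, then it is the lower end of some $S_j$ with $j>i$ and $\sigma_j=-\sigma_i$. So $v\in Y_{j-1}^{\sigma_i}\subseteq Y_i^{\sigma_i}$.
* If the top is a branch vertex, then $S_i$ is branching and $v\in Y_i^+\cup Y_i^-$.

We can therefore embed the rest of $S_i$ in $Y_{i-1}^{-\sigma_i}\setminus U$, as required.

**If $Y_m^{\sigma_m}=\emptyset$, then $\chi(D)$ is small.** Let $Z=V(D)\setminus\bigcup_i A_i$. For $v\in Z$ and a sign $\sigma$, let $\tau^\sigma(v)$ be the least $i$ with $v\notin Y_i^\sigma$, or $\infty$ if there is none. Since $v$ lies in no $A_i$, we have:

> If $\tau^\sigma(v)=i<\infty$, then $\sigma=\sigma_i$, and $v$ has fewer than $2n$ $\sigma$-neighbours in $Y_i^{-\sigma}$.

Consider an arc $v\to w$ of $D[Z]$. At least one of $\tau^+(v)$ and $\tau^-(w)$ is finite, because $Y_m^{\sigma_m}=\emptyset$. They are therefore distinct, since each step has only one sign. Assign the arc to $v$ if $\tau^+(v)<\tau^-(w)$, and to $w$ otherwise.

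If the arc is assigned to $v$, then $w\in Y^-_{\tau^+(v)}$. So each vertex receives at most $2n-1$ of its outgoing arcs. Symmetrically, it receives at most $2n-1$ of its incoming arcs. By (F2), $\chi(Z)\le8n-3$.

**Conclusion.** If $D$ does not contain $T$, then $Y_m^{\sigma_m}=\emptyset$, and so
$$\chi(D)\le8n-3+\sum_i\chi(A_i)\le8n-3+8(n-1)+40Ld^{3/4}.$$
If $T$ is a path, no segment is branching, and $\chi(D)\le8n-3+2(n-1)$. Both assertions follow. ∎

This proves Theorem 3, the case $k=1$ being trivial.

## 6. Proofs of Theorems 1 and 2

**Lemma 13.** Let $\varepsilon$ and $C$ be as in Lemma 10. Let $T$ be an oriented tree with $3\le|V(T)|\le d$. Let $\Lambda$ be a set of $\ell\ge C\log d$ leaves of $T$ that are all sinks or all sources. Then
$$u(T)\le u(T-\Lambda)+(2+\varepsilon)\ell.$$

*Proof.* By symmetry, assume that the leaves are sinks. Let $D$ satisfy $\chi(D)\ge u(T-\Lambda)+\lfloor(2+\varepsilon)\ell\rfloor$. Let $W$ be the set of vertices of out-degree less than $d$ in $D$. Apply Lemma 10 to $D[W]$ to obtain $A$. By (F1), $D-A$ contains a copy of $T-\Lambda$.

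First embed the leaves in $\Lambda$ whose neighbour is mapped into $W$. Each such image has at least $\ell$ out-neighbours in $A$, so these leaves can be given distinct images in $A$.

For each remaining leaf, the image of its neighbour has at least $d\ge|V(T)|$ out-neighbours in $D$. These leaves can therefore be embedded greedily. ∎

Fix $0<\varepsilon\le1$, and take $C$ from Lemma 10. Let $T$ have $k\ge d_0$ vertices, and put $d=2k$.

While the current tree has at least $2C\log d$ leaves, delete all its sink leaves or all its source leaves, whichever are more numerous. Lemma 13 applies to each deletion. We end with a subtree $T_0$ that has $n\ge1$ vertices and fewer than $2C\log d$ leaves. Using Proposition 12, or $u(T_0)=1$ if $n=1$, we obtain
$$u(T)\le(2+\varepsilon)(k-n)+16n+80C\,d^{3/4}\log d.\tag{2}$$

Taking $\varepsilon=1$ in (2) gives $u(T)\le16k+O(k^{3/4}\log k)$. This proves Theorem 1.

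For Theorem 2, note that $T_0$ is covered by the paths from one vertex to its leaves. Hence
$$n\le1+2C\operatorname{diam}(T)\log d.$$
If $\operatorname{diam}(T)=o(k/\log k)$, then $n=o(k)$ for each fixed $\varepsilon$, and (2) gives $u(T)\le(2+\varepsilon)k+o(k)$. Since $\varepsilon$ is arbitrary, Theorem 2 follows. ∎
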